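\documentclass[12pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\K}{\mathbf{K}}
\newcommand{\X}{\mathbf{X}}
\newcommand{\Gm}{\mathbf{G}_{\mathrm{m}}}
\newcommand{\Qb}{\overline{\Q}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cM}{\mathcal{M}}
\DeclareMathOperator{\Li}{Li}
\DeclareMathOperator{\Gal}{Gal}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}

\begin{document}

\title{On the number of terms in Zagier's formula for $\zeta_K(n)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
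We prove that, apart from two degenerate cases, the number of polylogarithms needed in Zagier's formula for $\zeta_K(n)$ tends to infinity as $K$ runs through the number fields of a given degree. The proof rests on a specialisation theorem for Steinberg relations over a base of arbitrary dimension, which we obtain by Vojta's method.
\end{abstract}

\maketitle

\section{Introduction}

The single-valued polylogarithm of weight $n \geq 2$ is the function
\begin{equation*}
\cL_n(z) = \Re_n \Bigl( \sum_{k=0}^{n-1} \frac{2^k B_k}{k!} \log^k |z| \, \Li_{n-k}(z) \Bigr),
\end{equation*}
where the $B_k$ are the Bernoulli numbers, and $\Re_n$ is the real part for odd $n$ and the imaginary part for even $n$. It is continuous on the Riemann sphere, vanishes at $0$ and $\infty$, and satisfies $\cL_n(\bar z) = (-1)^{n-1} \cL_n(z)$. We extend it by linearity to formal sums $\xi = \sum_{i=1}^r c_i [z_i]$ with $c_i \in \Q$.

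For a field $F$, we write $F^\times_\Q = F^\times \otimes \Q$. Let us say that a sum $\xi$ with arguments $z_i \in F \setminus \{0,1\}$ is \emph{admissible in weight $n$} if
\begin{equation} \label{eq admissible}
\sum_{i=1}^r c_i \; z_i^{\otimes (n-2)} \otimes \bigl( z_i \wedge (1-z_i) \bigr) = 0 \qquad \textrm{in } (F_\Q^\times)^{\otimes (n-2)} \otimes \Lambda^2 F_\Q^\times.
\end{equation}
For $n=2$, this is the condition defining the Bloch group. For $n \geq 3$, it is the first of the conditions defining Zagier's higher Bloch groups \cite{Zag91}.

Let $K \subset \Qb \subset \C$ be a number field of degree $d = r_1+2r_2$ and discriminant $D_K$. Put $\rho = \rho_n(K) = r_2$ if $n$ is even, and $\rho = r_1+r_2$ if $n$ is odd. Zagier conjectured in \cite{Zag91} that there are admissible sums $\xi_1,\ldots,\xi_\rho$ with arguments in $K$ such that
\begin{equation} \label{eq Zagier}
\zeta_K(n) \in \Q^\times \cdot \frac{\pi^{n(d-\rho)}}{\sqrt{|D_K|}} \, \det \bigl( \cL_n(\sigma_a \xi_b) \bigr)_{1 \leq a,b \leq \rho}.
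\end{equation}
Here $\sigma_a$ runs through the embeddings of $K$ in $\C$ up to conjugation, the real ones being omitted when $n$ is even. We refer to \cite{Zag07} for the case $n=2$, and to Goncharov \cite{Gon95} and Goncharov--Rudenko \cite{GR18} for proofs when $n=3$ and $n=4$.

For some fields the formula is very short. A well-known example \cite{Zag07} is
\begin{equation*}
\zeta_{\Q(\sqrt{-7})}(2) = \frac{4\pi^2}{21\sqrt{7}} \Bigl( 2 \cL_2 \Bigl( \frac{1+\sqrt{-7}}{2} \Bigr) + \cL_2 \Bigl( \frac{-1+\sqrt{-7}}{4} \Bigr) \Bigr),
\end{equation*}
and a formula with three terms for a cubic field was obtained recently by Men\dj{}u\v{s}i\'c \cite{Men26}. The general constructions, on the other hand, produce sums whose length grows with the discriminant. It is natural to ask whether this can be avoided: could a fixed number of dilogarithms suffice for all imaginary quadratic fields? The size of $\zeta_K(n)$ gives no information here, since the coefficients $c_i$ are arbitrary rational numbers.

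Let $\ell_n(K)$ be the least $r$ for which there are admissible sums $\xi_1,\ldots,\xi_\rho$, each having at most $r$ arguments, all in $K$, such that the determinant in \eqref{eq Zagier} is non-zero. We put $\ell_n(K) = \infty$ if there are no such sums. Two cases should be set aside, and we call them \emph{degenerate}. If $n$ is even and $K$ is totally real, then $\rho=0$. If $n$ is odd and $K$ is a CM field, then any sums which work for the maximal real subfield also work for $K$. In this article, we answer the above question in all other cases.

\begin{thm} \label{thm main}
Let $r,d \geq 1$. There are only finitely many number fields $K$ of degree $d$ such that $\ell_n(K) \leq r$ for some $n \geq 2$ with $(K,n)$ non-degenerate.
\end{thm}

In particular, $\ell_2(K)$ tends to infinity with $|D_K|$ for imaginary quadratic fields. We are not aware of an earlier result of this kind, even in this case. Theorem \ref{thm main} comes from the following Northcott property.

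\begin{thm} \label{thm Northcott}
Let $r,d \geq 1$. There is a finite set $\Sigma \subset \Qb \setminus \{0,1\}$ with the following property. Let $n \geq 2$, and let $\xi = \sum_{i=1}^r c_i [z_i]$ be admissible in weight $n$, with $[\Q(z_i):\Q] \leq d$ for all $i$. Then there are $z'_1,\ldots,z'_r \in \Sigma$ such that $\xi' = \sum_{i=1}^r c_i [z'_i]$ is admissible in weight $n$ and
\begin{equation*}
\cL_n(\sigma \xi) = \cL_n(\sigma \xi') \qquad (\sigma \in \Gal(\Qb/\Q)).
\end{equation*}
\end{thm}

The bound on the degree is necessary, as one sees by taking $\xi = [\zeta]$ with $\zeta$ a root of unity. The case $n=2$ has a geometric consequence.

\begin{cor} \label{cor hyperbolic}
Let $r,d \geq 1$. Consider the oriented cusped hyperbolic $3$-manifolds of finite volume whose invariant trace field has degree at most $d$, and which have a geometric ideal triangulation with at most $r$ distinct shapes. These manifolds have only finitely many invariant trace fields, and their volumes generate a finitely generated subgroup of $\R$.
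\end{cor}

This may be compared with Jeon's theorem \cite{Jeo14} that there are only finitely many hyperbolic $3$-manifolds of bounded volume and bounded trace field degree. In Corollary \ref{cor hyperbolic}, each shape may occur any number of times, so the volume is unbounded.

These results depend on a specialisation theorem. Let $\X = \mathbf{A}^1 \setminus \{0,1\}$, and let $S$ be an irreducible closed subvariety of $\X^r$ over $\Qb$, with coordinate functions $f_1,\ldots,f_r$. We denote by $\Gamma_S$ the span of the $f_i$ and $1-f_i$ in $\Qb(S)^\times_\Q$, and by $\Theta_S$ the span of the elements $f_i \wedge (1-f_i)$ in $\Lambda^2 \Gamma_S$.

\begin{thm} \label{thm specialisation}
Let $d \geq 1$. The points $z \in S(\Qb)$ with $[\Q(z):\Q] \leq d$ at which the evaluation map $\Theta_S \to \Lambda^2 \Qb^\times_\Q$ is not injective are not Zariski dense in $S$.
\end{thm}

When $S$ is a curve and $\Gamma_S$ contains no non-zero constant element, this follows from the bounded height theorem of Bombieri, Masser and Zannier \cite{BMZ99}; see \cite{AMZ17} for further results over curves. Habegger's theorem \cite{Hab09} covers higher dimensions, but only away from the anomalous subvarieties. These fill up $\X^r \subset \Gm^{2r}$ as soon as $r \geq 2$. Jeon overcame a similar difficulty for Dehn fillings by using the cusp shapes. In our setting the role is played by the Steinberg relation, and Theorem \ref{thm specialisation} is false for arbitrary wedge products: $t \wedge 2$ vanishes at all points $t=2^k$ of $\Gm$, and $t_1 \wedge t_2$ vanishes at all points $(a,a^k)$ of $\Gm^2$.

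The main difficulty is that the $z_i$ may have heights of very different sizes, which the coefficients $c_i$ can compensate. In Section \ref{sec scales}, we sort heights into scales by means of an ultrafilter. In Section \ref{sec Vojta}, we prove a form of Vojta's inequality adapted to these scales. Its hypothesis is checked in Section \ref{sec isotropy}, using the vanishing of the $2$-form attached to a Steinberg relation. Theorem \ref{thm specialisation} is proved in Section \ref{sec specialisation}, and the other statements are deduced in Section \ref{sec final}. The proof is ineffective and gives no rate of growth for $\ell_n(K)$. We also stress that our results concern admissible sums, and say nothing about other numerical relations between polylogarithms.

\section{The scales of heights} \label{sec scales}

We denote by $h$ the absolute logarithmic Weil height. The height of a finite family $(a_1,\ldots,a_s)$ of algebraic numbers is that of the projective point $(1:a_1:\cdots:a_s)$, and the height of a polynomial is that of its family of coefficients. The height extends to a seminorm on the real vector space $V = \Qb^\times \otimes \R$, which we write additively. This seminorm is a norm, because the logarithmic embedding of a group of $S$-units has discrete image.

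Let $I$ be a countable set with a non-principal ultrafilter. The expression ``almost all $\nu \in I$'', the limits, and the symbols $O$ and $o$ all refer to this ultrafilter. Let $\K$ be the corresponding ultrapower of $\Qb$. It is an algebraically closed field with the cardinality of $\C$, and we fix an embedding $\K \to \C$. An element $x \in \K$ is represented by a sequence $(x_\nu)$, and $h(x)$ stands for the sequence $(h(x_\nu))$.

A finitely generated $\Qb$-subalgebra of $\K$ has a natural homomorphism to $\Qb$ for almost all $\nu$, and each non-zero element has non-zero image for almost all $\nu$. By spreading out, any finite collection of varieties, points and rational maps over $\K$ specialises for almost all $\nu$ to a collection over $\Qb$ with the same geometric properties. We will usually omit $\nu$ from the notation.

A \emph{scale} is a sequence $H$ of positive real numbers tending to infinity. The elements of $\K$ of height $o(H)$ form an algebraically closed subfield containing $\Qb$, and so do the elements of height $O(H)$. For recent uses of ultraproducts and of such subfields in Diophantine geometry, see \cite{Hul26, Tor26}.

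\begin{definition}
A \emph{system} consists of scales $H_1,\ldots,H_m$ with $H_j = o(H_{j+1})$, and of tuples $x_j = (x_{j,1},\ldots,x_{j,g_j})$ of elements of $\K^\times$ with $h(x_j) = O(H_j)$. We attach to it the following objects:
\begin{itemize}
\item $k_j \subset \K$ is the field of elements of height $o(H_j)$;
\item $Y_j \subset \Gm^{g_j}$ is the smallest closed subvariety defined over $k_j$ containing $x_j$;
\item $Y \subset \Gm^g$ is the product over $\C$ of the $Y_j$, where $g = \sum_j g_j$;
\item $X_{j,i}$ are the coordinate functions on $Y$, and $\eta(w) = \sum_{j,i} w_{j,i} \, dX_{j,i}/X_{j,i}$;
\item $\epsilon = \epsilon_\nu : \R^g \to V$ is the linear map $w \mapsto \sum_{j,i} H_j^{-1} w_{j,i} \, x_{j,i}$;
\item $N = \{ w \in \R^g : \lim h(\epsilon(w)) = 0\}$ is the \emph{null space} of the system.
\end{itemize}
\end{definition}

The variety $Y$ is irreducible, since the fields $k_j$ are algebraically closed. We will produce elements of $N$ by means of the following lemma.

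\begin{lem} \label{lem limit}
Let $W$ be a finite-dimensional real vector space, and let $\epsilon_\nu : W \to V$ be linear maps such that $h(\epsilon_\nu(w)) = O(1)$ for each $w \in W$. Let $N$ be the space of those $w$ for which $\lim h(\epsilon_\nu(w))=0$. If $\omega_\nu \in \Lambda^2 W$ is killed by $\Lambda^2 \epsilon_\nu$ and tends to $\omega$, then $\omega \in N \wedge W$.
\end{lem}

\begin{proof}
Fix a Euclidean structure on $W$. The dimension $s$ of $\ker \epsilon_\nu$ is the same for almost all $\nu$. We may write $\omega_\nu = \sum_{k=1}^s w_{k,\nu} \wedge w'_{k,\nu}$, where $(w_{k,\nu})_k$ is an orthonormal basis of $\ker \epsilon_\nu$ and the $w'_{k,\nu}$ are bounded. Since the maps $\epsilon_\nu$ are uniformly bounded, the limit of $w_{k,\nu}$ belongs to $N$.
\end{proof}

\section{The Vojta inequality} \label{sec Vojta}

The result of this section is a variant of the inequalities of Vojta \cite{Voj96} and R\'emond \cite{Rem05}, and its proof follows their method. We give the details because the varieties $Y_j$ vary with $\nu$, and because we make no assumption on their subvarieties.

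We first recall Faltings's product theorem \cite{Fal91}. We write $\partial^\kappa$ for the divided partial derivative of multi-index $\kappa = (\kappa_1,\ldots,\kappa_m)$, and $|\cdot|$ for the $\ell^1$-norm.

\begin{thm}[Faltings] \label{thm product}
Let $u_1,\ldots,u_m \geq 1$ and $\varepsilon > 0$. There is a constant $c$ with the following property. Let $d_1,\ldots,d_m$ be integers with $d_j \geq c \, d_{j+1}$ for $j<m$ and $d_m \geq c$. Let $G \in \Qb[T_1,\ldots,T_m]$ be non-zero, of degree at most $d_j$ in the block $T_j$ of $u_j$ variables. Suppose that $t=(t_1,\ldots,t_m)$ is an algebraic point with $\partial^\kappa G(t) = 0$ whenever $\sum_j |\kappa_j|/d_j \leq \varepsilon$. Then some $t_j$ is a zero of a non-zero polynomial of degree at most $c$ and height at most $c \, (d_1 + h(G))/d_j$.
\end{thm}

This follows from the explicit version of Evertse \cite[Corollary]{Eve95}, which places some $t_j$ on a proper subvariety whose degree and height satisfy such bounds. The polynomial is then obtained from the Chow form. The case $m=1$ is included by adding a dummy block with $d_2=1$.

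\begin{pro} \label{pro Vojta}
For any system with $\dim Y > 0$, the forms $\eta(w)$ with $w \in N$ do not span $\Omega^1_{\C(Y)/\C}$.
\end{pro}

\begin{proof}
Put $u_j = \dim Y_j$ and $u = \sum_j u_j$. If $u_j=0$ then $h(x_j)=o(H_j)$, and the block $x_j$ affects neither $\eta(w)$ nor $\lim h(\epsilon(w))$. So we may assume that all $u_j$ are positive. Suppose for a contradiction that
\begin{equation*}
\alpha = \eta(w_1) \wedge \cdots \wedge \eta(w_u) \neq 0 \qquad \textrm{with } w_1,\ldots,w_u \in N.
\end{equation*}
Below, $C, C_0, C_1, \ldots$ denote positive integers which depend neither on $\nu$ nor on the parameters $L$, $b$, $D$ introduced in Step 2.

\emph{Step 1: a monomial map of large degree.} Choose a smooth projective model of $Y_j$ over $k_j$, with a simple normal crossing divisor outside which the $X_{j,i}$ are units. Let $Y^\circ$ be the product over $\C$ of the complements of these divisors. Since $\alpha$ is a non-zero logarithmic form, its class in $H^u(Y^\circ,\C)$ is non-zero \cite[Corollaire 3.2.14]{Del71}. This class comes from $H^u(\Gm^g,\C)$, which is pure of weight $2u$. By strictness, it is non-zero in the quotient of weight $2u$ of $H^u(Y^\circ,\C)$. Therefore $\alpha$ has a non-zero iterated residue at some point $p=(p_j)$, where $u_j$ boundary components meet at $p_j$. Let $M_j : \Z^{g_j} \to \Z^{u_j}$ give the orders of monomials along these components, and let $M = \bigoplus_j M_j$. Up to sign, the residue is
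\begin{equation*}
\det(Mw_1,\ldots,Mw_u) \neq 0.
\end{equation*}

Put $A = H_m^2$ and $a_j = \lceil A/H_j \rceil$. Then $a_j \to \infty$, $a_{j+1} = o(a_j)$, $a_j H_j \sim A$ and $a_1 = o(A)$. For $1 \leq l \leq u$, let $e_l \in \Z^g$ be obtained by multiplying the $j$-th block of $w_l$ by $a_j$, for each $j$, and rounding. Put $\phi_l = X^{e_l}$ and $x=(x_1,\ldots,x_m)$. In the space $V$, the element $\phi_l(x)$ differs from $A \epsilon(w_l)$ by an element of height $O(H_m)$. Hence
\begin{equation} \label{eq small}
h(\phi_l(x)) = o(A).
\end{equation}
From now on, we work on the specialisation $Y_\nu$ of $\prod_j Y_j$ at $\nu$. The lexicographic valuation at $p$ has value group $\Z^u$, and takes the value $Me_l$ on $\phi_l$. These values are linearly independent, so they generate the value group of the subfield $\Qb(\phi_1,\ldots,\phi_u)$. The degree $\delta$ of $\Qb(Y_\nu)$ over this subfield is thus finite, and
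\begin{equation} \label{eq degree}
\delta \geq |\det(Me_1,\ldots,Me_u)| \geq C^{-1} \prod_j a_j^{u_j}.
\end{equation}
We choose monomials $\mu_1,\ldots,\mu_\delta$ in the $X_{j,i}$ forming a basis of this extension.

\emph{Step 2: the auxiliary identity.} Choose a transcendence basis $T_j$ of $k_j(Y_j)/k_j$ among the coordinates $X_{j,i}$, and let $t_j$ be its value at $x_j$. Choose a primitive element $R_j$ of $k_j(Y_j)$ over $k_j(T_j)$ which is integral over $k_j[T_j]$, with minimal polynomial $\pi_j$. Let $Q_j \in k_j[T_j]$ be a non-zero multiple of the discriminant of $\pi_j$ such that $Q_j X_{j,i}^{\pm 1} \in k_j[T_j,R_j]$ for all $i$. Note that $Q_j(t_j) \neq 0$, since $t_j$ is algebraically independent over $k_j$. Let $\tau$ be one of the variables in $T_1$. Since $\tau(x) \notin k_1$, we have
\begin{equation} \label{eq tau}
a_1 h(\tau(x)) \geq C_0^{-1} A.
\end{equation}

After specialisation, the ring $\mathcal{O} = \Qb[T,R_1,\ldots,R_m]$ is free of bounded rank over $\Qb[T]$, with a basis of monomials in the $R_j$. In this basis, multiplication by $Q_j$ or by $Q_j X_{j,i}^{\pm 1}$ is given by a matrix over $\Qb[T_j]$ of bounded degree and of height $o(H_j)$.

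Let $L$ and $b$ be positive integers independent of $\nu$, to be fixed below, and put $B=Lb$. Let $D=D_\nu$ be an integer so large that the quantities below which depend on $\nu$ but not on $D$ are $o(D)$. Consider the set
\begin{equation*}
\cM = \bigl\{ \mu_i \, \phi_1^{\beta_1} \cdots \phi_u^{\beta_u} : \; 1 \leq i \leq \delta, \; 0 \leq \beta_l < BD \bigr\}.
\end{equation*}
It consists of $\delta (BD)^u$ monomials, which are linearly independent on $Y_\nu$. We look for linear combinations $F_0,\ldots,F_{L-1}$ of these monomials, not all zero, such that
\begin{equation} \label{eq auxiliary}
\sum_{l=0}^{L-1} F_l \, \tau^{l b D a_1} = 0 \qquad \textrm{on } Y_\nu.
\end{equation}
In each monomial occurring here, the exponent of the $j$-th block has $\ell^1$-norm at most $E_j = CBDa_j$. Put $Q = \prod_j Q_j^{E_j}$. The product of such a monomial by $Q$ acts on $\mathcal{O}$ as a product of the above matrices, with $E_j$ factors from the $j$-th block. The resulting matrices have degree at most $CE_j$ in $T_j$, and the family of all their coefficients has height $\sum_j E_j \, o(H_j) = o(DA)$.

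By \eqref{eq degree}, the identity \eqref{eq auxiliary} thus amounts to at most $C_1 \delta (BD)^u$ linear equations of height $o(DA)$, in $L \delta (BD)^u$ unknowns. They are defined over a number field independent of $D$. We take $L = 2C_1$. Siegel's lemma \cite[Section 2.9]{BG06} then provides a non-trivial solution whose family of coefficients has height $o(DA)$.

\emph{Step 3: non-vanishing.} Since $Q_j(t_j) \neq 0$, the functions $T-t$ are local coordinates on $Y_\nu$ at $x$. We take derivatives with respect to them, and call $\sum_j |\kappa_j|/(Da_j)$ the \emph{weight} of $\kappa$. We claim that for almost all $\nu$, there are $l$ and $\kappa$ of weight at most $1$ with $\partial^\kappa F_l(x) \neq 0$.

Suppose not. Take $F_l \neq 0$, and let $G \in \Qb[T]$ be the determinant of the multiplication by $QF_l$ on $\mathcal{O}$. This is a non-zero polynomial of height $o(DA)$, and of degree at most $d_j = C_2 BDa_j$ in $T_j$. It is a multiple of $QF_l$ in $\mathcal{O}$, so $\partial^\kappa G(t)=0$ for every $\kappa$ of weight at most $1$. We apply Theorem \ref{thm product} with $\varepsilon = 1/(C_2B)$. For some $j$ and almost all $\nu$, the point $t_j$ is a zero of a non-zero polynomial of bounded degree and of height
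\begin{equation*}
O\bigl( (d_1+h(G))/d_j \bigr) = o(A/a_j) = o(H_j).
\end{equation*}
Then $t_j$ is algebraically dependent over $k_j$, which is absurd. This proves the claim.

Let $\kappa$ have minimal weight among the multi-indices for which some $\partial^\kappa F_l(x)$ is non-zero. We have $|\kappa_j| \leq Da_j$. Applying $\partial^\kappa$ to \eqref{eq auxiliary} and using Leibniz's rule, we see that $\tau(x)^{bDa_1}$ is a root of the non-zero polynomial $\sum_l \partial^\kappa F_l(x) Z^l$. With \eqref{eq tau}, this gives
\begin{equation} \label{eq lower}
b \, C_0^{-1} DA \leq h \bigl( (\partial^\kappa F_l(x))_l \bigr) + \log 2.
\end{equation}

\emph{Step 4: the height of the derivatives.} Fix $j$, and put $T' = T_j-t_j$ and $R' = R_j - R_j(x)$. Since $R_j(x)$ is a simple root, the equation $\pi_j=0$ takes the form $R' = \Phi(T',R')$, where the polynomial $\Phi$ has no constant term and no term in $R'$ alone of degree $1$. Moreover, each function $(X_{j,i}/x_{j,i})^{\pm 1}$ is a quotient of two polynomials in $T', R'$ with constant term $1$. All these polynomials have bounded degree and height $O(H_j)$.

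For a place $v$, let $\gamma_{j,v}$ be the maximum of $1$ and of the $v$-adic absolute values of their coefficients. Rescaling $T'$ by a factor of absolute value $\gamma_{j,v}^{-2}$, and $R'$ by a factor of absolute value $\gamma_{j,v}^{-1}$, makes all coefficients at most $1$ in absolute value. So the Taylor coefficient of order $\kappa_j$ of $(X_{j,i}/x_{j,i})^{\pm 1}$ is bounded by $\gamma_{j,v}^{2|\kappa_j|}$ if $v$ is finite. If $v$ is infinite, the method of majorants gives the bound $(C\gamma_{j,v}^2)^{|\kappa_j|}$. These bounds hold for every multi-index. Multiplying at most $E_j$ such series for each $j$, we find for all $\mu \in \cM$
\begin{equation*}
|\partial^\kappa \mu(x)|_v \leq |\mu(x)|_v \prod_j \gamma_{j,v}^{2|\kappa_j|} \cdot
\begin{cases} 1 & \textrm{if $v$ is finite,} \\ \prod_j 2^{u_j E_j} (2C)^{|\kappa_j|} & \textrm{if $v$ is infinite.} \end{cases}
\end{equation*}
The family $(\mu(x))_{\mu \in \cM}$ has height $o(DA)$ by \eqref{eq small}. We also have $E_j = o(DA)$ and $\log |\cM| = o(DA)$. Summing over the places, we obtain
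\begin{equation*}
h \bigl( (\partial^\kappa F_l(x))_l \bigr) \leq C \sum_j |\kappa_j| H_j + o(DA) \leq C_3 DA + o(DA).
\end{equation*}
This contradicts \eqref{eq lower} if we choose $b > C_0 C_3$.
\end{proof}

\section{The isotropy condition} \label{sec isotropy}

We extend $\eta$ to a map from $\Lambda^2 \R^g$ to the $2$-forms on $Y$. Our aim in this section is to prove the following statement.

\begin{pro} \label{pro isotropy}
Consider a system in which each tuple $x_j$ is multiplicatively independent modulo $k_j^\times$. Let $\omega = \omega_1+\cdots+\omega_m$ with $\omega_j \in \Lambda^2 \R^{g_j}$. If $\eta(\omega) = 0$ and $\omega \in N \wedge \R^g$, then $\omega=0$.
\end{pro}

We need a lemma which goes back to Ax \cite{Ax71}. Put $E = \C(Y)$, and define $\eta(w)$ for $w \in E^g$ by the same formula as before. Let $\cD$ be a set of $\C$-derivations of $E$, and let $E_0$ be its field of constants, which is algebraically closed in $E$. Put $\Pi = \{e \in \Z^g : X^e \in E_0\}$.

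\begin{lem} \label{lem Ax}
Let $w_1,\ldots,w_s \in E_0^g$ be linearly independent over $E_0$ modulo $\Pi \otimes E_0$. If the forms $\eta(w_k)$ vanish on $\cD$, then their images in $\Omega^1_{E/E_0}$ are linearly independent over $E$.
\end{lem}

\begin{proof}
These images are closed and vanish on $\cD$, so they are killed by the Lie derivative along any element of $\cD$. Take a shortest linear relation, with one coefficient equal to $1$. Applying the Lie derivatives shows that all its coefficients lie in $E_0$. We get $\eta(w)=0$ in $\Omega^1_{E/E_0}$ for some $w \in E_0^g$ outside $\Pi \otimes E_0$. Taking residues gives $\sum_{j,i} w_{j,i} \, v(X_{j,i}) = 0$ for every divisorial valuation $v$ of $E/E_0$. These equations have integer coefficients, and their integer solutions form the group $\Pi$. So $w \in \Pi \otimes E_0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pro isotropy}]
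By assumption, no non-trivial monomial is constant on $Y$. Taking residues, we see that $\eta$ is injective on $\R^g$.

Suppose that $\omega \neq 0$. Let $U$ be the smallest subspace of $\R^g$ such that $\omega \in \Lambda^2 U$. It is the direct sum of subspaces $U_j \subset \R^{g_j}$. Put $N_0 = N \cap U$. Since $U/N_0$ embeds in $\R^g/N$, we have $\omega \in N_0 \wedge U$. Let $\cD$ be the space of derivations on which $\eta(N_0)$ vanishes, and define $E_0$ and $\Pi$ as above. We write $\Pi_\R = \Pi \otimes \R$.

Choose a basis $w_1,\ldots,w_s$ of $N_0$ such that $w_1,\ldots,w_p$ is a basis of $N_0 \cap \Pi_\R$. Any form vanishing on $\cD$ is an $E$-linear combination of the $\eta(w_k)$. In $\Omega^1_{E/E_0}$, the forms $\eta(w_k)$ with $k \leq p$ are zero, and the others are linearly independent by Lemma \ref{lem Ax}. Using the lemma once more for (a), we deduce:
\begin{enumerate}
\item[(a)] if $w \in E_0^g$ and $\eta(w)$ vanishes on $\cD$, then $w \in (N_0+\Pi_\R) \otimes_\R E_0$;
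\item[(b)] for $e \in \Pi$, the form $\eta(e)$ is an $E$-linear combination of $\eta(w_1),\ldots,\eta(w_p)$.
\end{enumerate}

Let us show that
\begin{equation} \label{eq U}
U \subset N_0 + \Pi_\R.
\end{equation}
Write $\omega = \sum_{k=1}^s w_k \wedge w'_k$. It suffices to prove that each $w'_k$ lies in $N_0+\Pi_\R$. Contracting the identity $\eta(\omega)=0$ with $\partial \in \cD$, we get
\begin{equation} \label{eq contraction}
\sum_{k=1}^s \langle \eta(w'_k), \partial \rangle \, \eta(w_k) = 0.
\end{equation}
Reading this in $\Omega^1_{E/E_0}$, we find $\langle \eta(w'_k), \partial \rangle = 0$ for $k>p$. These indices are then settled by (a). Now let $\partial'$ be a derivation of $E_0/\C$, extended to $E$. For $k \leq p$, the element $y_k = \langle \eta(w_k), \partial' \rangle$ belongs to $E_0$. By \eqref{eq contraction}, the form $\eta(\sum_{k \leq p} y_k w'_k)$ vanishes on $\cD$. If $\lambda$ is a real linear form vanishing on $N_0+\Pi_\R$, then (a) gives $\sum_{k \leq p} \lambda(w'_k) y_k = 0$. This holds for all $\partial'$, so the form $\eta(\sum_{k \leq p} \lambda(w'_k) w_k) \in \Omega^1_{E_0/\C}$ is zero. Since $\eta$ is injective, we get $\lambda(w'_k)=0$ for $k \leq p$, which proves \eqref{eq U}.

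It follows from \eqref{eq U} that $\cD$ is exactly the space of derivations on which $\eta(U)$ vanishes. For $\partial \in \cD$, let $\partial_j$ be the derivation which agrees with $\partial$ on $\C(Y_j)$ and is zero on the other factors. Since $U = \bigoplus_j U_j$, we have $\partial_j \in \cD$. If $e=(e_j) \in \Pi$, then $\partial \log X^{e_j} = \partial_j \log X^e = 0$. Consequently
\begin{equation*}
\Pi = \Pi_1 \oplus \cdots \oplus \Pi_m \qquad \textrm{with } \Pi_j \subset \Z^{g_j}.
\end{equation*}
Moreover $\Pi \neq 0$. Otherwise $U=N_0$ and $p=0$, so the forms $\eta(w_k)$ would be linearly independent over $E$, and $\eta$ would be injective on $\Lambda^2 U$.

We now form a new system, replacing $x_j$ by the tuple of the $x_j^e$, where $e$ runs through a basis of $\Pi_j$. Its variety $Y'$ is dominated by $Y$ and has positive dimension. Its null space is $N \cap \Pi_\R$, which contains $w_1,\ldots,w_p$. By (b), the corresponding forms span $\Omega^1_{\C(Y')/\C}$. This contradicts Proposition \ref{pro Vojta}.
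\end{proof}

\section{The specialisation theorem} \label{sec specialisation}

We will use two properties of the elements $f \wedge (1-f)$. The first is that $d\log f \wedge d\log(1-f) = 0$. The second is the triviality of their tame symbols, in the following form.

\begin{lem} \label{lem tame}
Let $k$ be an algebraically closed subfield of a field $F$. Let $\theta \in \Lambda^2 F^\times_\Q$ be a linear combination of elements $f \wedge (1-f)$. If $\theta \in k^\times_\Q \wedge F^\times_\Q$, then $\theta \in \Lambda^2 k^\times_\Q$.
\end{lem}

\begin{proof}
We may assume that $F$ is finitely generated over $k$. Write $\theta = \sum_l a_l \wedge y_l$, where the $a_l \in k^\times_\Q$ are linearly independent. For a divisorial valuation $v$ of $F/k$, the tame symbol of $\theta$ is $\pm \sum_l v(y_l) a_l$. Hence $v(y_l)=0$ for all $v$, and $y_l \in k^\times_\Q$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm specialisation}]
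We write $\Gamma = \Gamma_S$ and $\Theta = \Theta_S$. Suppose that the points in question are Zariski dense. Since $S$ has countably many closed subsets, we can choose a sequence $(z_\nu)$ of such points having only finitely many terms in each proper closed subset. Fix a non-principal ultrafilter on the index set $I$. Evaluation at $(z_\nu)$ gives an embedding $\Qb(S) \to \K$. For each $\nu$, let $\theta_\nu \in \Theta$ be a non-zero element which vanishes at $z_\nu$.

\emph{Step 1: the filtration by scales.} Let $\Gamma_0$ be the space of elements of $\Gamma$ of bounded height. The values at $z_\nu$ of a monomial in the $f_i$ and $1-f_i$ have degree at most $d$. If their height is bounded, then almost all of them are equal, by Northcott's theorem. So $\Gamma_0 = \Gamma \cap \Qb^\times_\Q$.

The height of any other element of $\Gamma$ is a scale. Since $\Gamma$ is finite-dimensional, we obtain a filtration $\Gamma_0 \subset \Gamma_1 \subset \cdots \subset \Gamma_m = \Gamma$ and scales $H_j$ with $H_j = o(H_{j+1})$, such that each element of $\Gamma_j \setminus \Gamma_{j-1}$ has height of the same order as $H_j$. We put $H_0=1$ and $\Gamma_{-1}=0$. For $0 \leq j \leq m$, choose a tuple $x_j$ of monomials in the $f_i$ and $1-f_i$ which gives a basis of $\Gamma_j/\Gamma_{j-1}$. The tuples $x_1,\ldots,x_m$ form a system, and each of them is multiplicatively independent modulo the corresponding $k_j^\times$.

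Put $\Theta_j = \Theta \cap \Lambda^2 \Gamma_j$, and let $\theta \mapsto \bar\theta$ be the natural map
\begin{equation*}
\Theta_j \to \Lambda^2(\Gamma_j/\Gamma_{j-1}) = \Lambda^2 \Q^{g_j}.
\end{equation*}
For $j \geq 1$ we have $\Gamma \cap (k_j)^\times_\Q = \Gamma_{j-1}$. By Lemma \ref{lem tame}, the kernel of this map is therefore $\Theta_{j-1}$. Moreover, the image of $\theta \in \Theta_j$ under $d\log \wedge d\log$ is zero in $\Omega^2_{\K/k_j}$, where the elements of $\Gamma_{j-1}$ do not contribute. Thus
\begin{equation} \label{eq isotropic}
\eta(\bar\theta) = 0 \quad \textrm{on } Y_j \qquad (\theta \in \Theta_j, \; j \geq 1).
\end{equation}

\emph{Step 2: the limit of the relations.} Choose complements $\Theta_j = \Theta_{j-1} \oplus \Theta^j$, and a norm on $\Theta \otimes \R$. Write $\theta_\nu = \sum_{j=0}^m \theta_{j,\nu}$ accordingly. After multiplying $\theta_\nu$ by a real number, we may assume that $\max_j H_j^2 \|\theta_{j,\nu}\| = 1$. Put
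\begin{equation*}
\omega_j = \lim H_j^2 \, \bar\theta_{j,\nu} \in \Lambda^2 \R^{g_j} \qquad (0 \leq j \leq m).
\end{equation*}
The $\omega_j$ are not all zero, since $\theta \mapsto \bar\theta$ is injective on $\Theta^j$. By \eqref{eq isotropic}, we have $\eta(\omega_j)=0$ for $j \geq 1$.

Let $W_0 = \R^{g_0}$, $W_+ = \bigoplus_{j \geq 1} \R^{g_j}$ and $\omega_+ = \sum_{j \geq 1} \omega_j$. For each $\nu$, we identify $\Gamma \otimes \R$ with $W_0 \oplus W_+$ using the basis $(H_j^{-1} x_{j,i})$. Evaluation at $z_\nu$ becomes a map $\epsilon_\nu : W_0 \oplus W_+ \to V$. On $W_+$, it is the map attached to our system. On $W_0$, it is injective and independent of $\nu$. The element $\theta_\nu$ becomes an element $\omega^{(\nu)}$ of the kernel of $\Lambda^2 \epsilon_\nu$. The coordinates of $\theta_{j,\nu}$ belonging to the blocks $j', j'' \leq j$ are $O(H_{j'} H_{j''}/H_j^2)$, so that
\begin{equation} \label{eq limit}
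\lim \omega^{(\nu)} = \omega_0 + \omega_+.
\end{equation}

\emph{Step 3: removing the constant part.} We claim that $\omega_+=0$. To eliminate $\omega_0$, we compare two distant terms of the sequence. Give $I \times I$ the ultrafilter whose limit is $\lim_\nu \lim_{\nu'}$. The tuples
\begin{equation*}
x_1(z_\nu), \ldots, x_m(z_\nu), \; x_1(z_{\nu'}), \ldots, x_m(z_{\nu'})
\end{equation*}
form a system with $2m$ scales, because $H_{m,\nu} = o(H_{1,\nu'})$. Each projection to $I$ gives an embedding of $\Qb(S)$ in the new ultrapower, with the same filtration of $\Gamma$. So the multiplicative independence and the identities \eqref{eq isotropic} hold for the new system, for the same reasons as before.

Let $W'_+$ be a second copy of $W_+$, and let $\omega'_+$ be the copy of $\omega_+$. Put $W = W_0 \oplus W_+ \oplus W'_+$, and map it to $V$ by $\epsilon_\nu$ on $W_0 \oplus W_+$ and by $\epsilon_{\nu'}$ on $W_0 \oplus W'_+$. The difference between $\omega^{(\nu)}$ and the copy of $\omega^{(\nu')}$ is killed by this map, and it tends to $\omega_+ - \omega'_+$ by \eqref{eq limit}. By Lemma \ref{lem limit}, the element $\omega_+ - \omega'_+$ becomes zero in $\Lambda^2(W/\widetilde N)$, where $\widetilde N \subset W$ is the space of vectors whose height tends to $0$. The null space $N$ of the new system is $\widetilde N \cap (W_+ \oplus W'_+)$, and $(W_+ \oplus W'_+)/N$ embeds in $W/\widetilde N$. Hence
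\begin{equation*}
\omega_+ - \omega'_+ \in N \wedge (W_+ \oplus W'_+).
\end{equation*}
Proposition \ref{pro isotropy} gives $\omega_+ - \omega'_+=0$, which proves the claim.

Finally, we apply Lemma \ref{lem limit} to the original sequence. By \eqref{eq limit}, the element $\omega_0 \in \Lambda^2 W_0$ becomes zero modulo the vectors whose height tends to $0$. But no non-zero vector of $W_0$ has this property, since $h$ is a norm on $V$. So $\omega_0=0$ as well, contradicting Step 2.
\end{proof}

\section{Final step} \label{sec final}

It remains to pass from Steinberg relations to polylogarithms. We keep the notation $S$, $f_i$, $\Gamma_S$, $\Theta_S$ from the introduction. The first lemma shows that weight $2$ controls all weights.

\begin{lem} \label{lem weights}
Let $z \in S(\Qb)$ be a point at which evaluation is injective on $\Theta_S$. If $\sum_i c_i [z_i]$ is admissible in weight $n$, then so is $\sum_i c_i [f_i]$.
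\end{lem}

\begin{proof}
We view $\theta_i = f_i \wedge (1-f_i)$ as an alternating form on the dual $\Gamma_S^*$. For $\lambda_k \in \Gamma_S^*$, put
\begin{equation*}
\beta(\lambda_1,\ldots,\lambda_{n-2}) = \sum_i c_i \, \lambda_1(f_i) \cdots \lambda_{n-2}(f_i) \, \theta_i \in \Theta_S.
\end{equation*}
This is symmetric in the $\lambda_k$, and we must show that it is always zero. Let $P \subset \Gamma_S^*$ be the space of forms which factor through evaluation at $z$. By assumption, an element of $\Theta_S$ vanishing on $P \times P$ is zero.

We argue by induction on the number of $\lambda_k$ outside $P$. If there are none, the result follows from the admissibility of $\sum_i c_i [z_i]$. Otherwise, say $\lambda_1 \notin P$. Since $f_i \wedge \theta_i=0$, we have for $\mu, \mu' \in P$
\begin{equation*}
\beta(\lambda_1,\lambda_2,\ldots)(\mu,\mu') = - \beta(\mu,\lambda_2,\ldots)(\mu',\lambda_1) - \beta(\mu',\lambda_2,\ldots)(\lambda_1,\mu).
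\end{equation*}
The right-hand side is zero by induction. Hence $\beta(\lambda_1,\lambda_2,\ldots)=0$.
\end{proof}

The next lemma is Zagier's criterion for functional equations \cite[Section 7]{Zag91}. We include a proof since $S$ need not be rational.

\begin{lem} \label{lem constant}
If $\sum_i c_i [f_i]$ is admissible in weight $n$, then $\sum_i c_i \cL_n(f_i)$ is constant on $S(\C)$.
\end{lem}

\begin{proof}
For $2 \leq q \leq n$ and linear maps $\lambda_k : \Gamma_S \to \R$, put
\begin{equation*}
\Psi_q(z; \lambda_1,\ldots,\lambda_{n-q}) = \sum_i c_i \, \lambda_1(f_i) \cdots \lambda_{n-q}(f_i) \, \cL_q(f_i(z)) \qquad (z \in S(\C)).
\end{equation*}
We show by induction on $q$ that $\Psi_q$ is independent of $z$, and is zero when one of the $\lambda_k$ vanishes on the constants.

By the differential equation of the polylogarithm \cite[Section 2]{Gon02}, the form $d\cL_q(f)$ is a linear combination of the forms
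\begin{gather*}
\cL_k(f) \log^{q-1-k}|f| \; \mu(f) \qquad (2 \leq k < q), \\
\log^{q-2}|f| \, \bigl( \log|f| \, \mu(1-f) - \log|1-f| \, \mu(f) \bigr),
\end{gather*}
where $\mu$ stands for $d\log|\cdot|$ or $d\arg$. Fix a tangent vector at a smooth point $z$ of $S(\C)$. Then $\log|\cdot|$ and $\mu$ define linear maps $\Gamma_S \to \R$, and $\mu$ vanishes on the constants. The forms of the first kind contribute to $d\Psi_q$ values of $\Psi_k$ with one argument equal to $\mu$, and these are zero by induction. The contribution of the forms of the second kind is zero by \eqref{eq admissible}. So $\Psi_q$ is constant on the smooth locus, which is connected and dense, and hence on $S(\C)$.

The maps $\Gamma_S \to \R$ vanishing on the constants are spanned by the valuations $v$ along the prime divisors of a normal projective model of $S$. Take $\lambda_1=v$, and let $z$ tend to a general point of the divisor. If $v(f_i) \neq 0$, then $f_i(z)$ tends to $0$ or $\infty$, and $\cL_q(f_i(z))$ tends to $0$. So the constant $\Psi_q(z;v,\lambda_2,\ldots)$ is zero. This completes the induction, and the lemma is the case $q=n$.
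\end{proof}

\begin{proof}[Proof of Theorem \ref{thm Northcott}]
The point $z=(z_1,\ldots,z_r)$ of $\X^r$ has degree at most $d^r$. By Theorem \ref{thm specialisation} and Noetherian induction, there is a finite family of irreducible closed subvarieties of $\X^r$ such that every point of degree at most $d^r$ lies on a member $S$ for which evaluation at this point is injective on $\Theta_S$. Choose one algebraic point on each member, and let $\Sigma$ be the set of coordinates of the chosen points.

Let $S$ be a member attached to $z$, and let $z'$ be its chosen point. By Lemma \ref{lem weights}, the sum $\sum_i c_i [f_i]$ is admissible on $S$. So it is admissible at $z'$, and also on each conjugate variety $\sigma S$. Since $\sigma z$ and $\sigma z'$ both lie on $\sigma S$, Lemma \ref{lem constant} gives $\cL_n(\sigma\xi) = \cL_n(\sigma\xi')$.
\end{proof}

In the two remaining proofs, $k$ denotes the Galois closure of $\Q(\Sigma)$. This number field depends only on $r$ and $d$.

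\begin{proof}[Proof of Corollary \ref{cor hyperbolic}]
Let $M$ be such a manifold, and let $\xi$ be the sum of the shapes of its tetrahedra. The shapes lie in the invariant trace field \cite[Theorem 2.4]{NR92}, and $\xi$ is admissible in weight $2$ \cite{NY99}. By Theorem \ref{thm Northcott}, the volume $\cL_2(\xi)$ of $M$ is an integer combination of the numbers $\cL_2(z')$ with $z' \in \Sigma$.

If $\sigma$ fixes $k$, then $\cL_2(\sigma \xi) = \cL_2(\xi)$. In other words, the conjugate by $\sigma$ of the holonomy representation has the same volume as $M$. By volume rigidity \cite{Fra04}, it is discrete and faithful. By the Mostow--Prasad theorem and the positivity of its volume, it is conjugate to the holonomy in $\mathrm{PSL}_2(\C)$. So $\sigma$ fixes the invariant trace field, which is therefore one of the finitely many subfields of $k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm main}]
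Suppose that $\ell_n(K) \leq r$, and let $\xi_1,\ldots,\xi_\rho$ be sums as in the definition of $\ell_n(K)$. The functions $\sigma \mapsto \cL_n(\sigma \xi_b)$ on $\Gal(\Qb/\Q)$ are linearly independent. They are right invariant under $\Gal(\Qb/K)$, and also under $\Gal(\Qb/k)$ by Theorem \ref{thm Northcott}. So they depend only on the restriction of $\sigma$ to $K' = K \cap k$. Since complex conjugation multiplies them by $(-1)^{n-1}$, we get
\begin{equation*}
\rho_n(K) \leq \rho_n(K').
\end{equation*}
If $n$ is even, then $0 < r_2(K) \leq r_2(K')$, while $r_2(K) \geq [K:K'] \, r_2(K')$. This forces $K=K'$. If $n$ is odd, then $K$ and $K'$ have the same unit rank, and since $K$ is not a CM field, we have again $K=K'$. In both cases $K$ is a subfield of $k$, which leaves finitely many possibilities.
\end{proof}

\end{document}
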